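\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theoint}{Theorem}
\renewcommand{\thetheoint}{\Alph{theoint}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem*{notations}{Notations}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\be}{\mathbf{e}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ad}{Ad}

\title{The exponent $27/40$ for the sup-norm of $SL(3)$ Hecke--Maass cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every $L^2$-normalized Hecke--Maass cusp form for $SL_3(\Z)$ of Laplace eigenvalue $\lambda$ is $O(\lambda^{27/40+\epsilon})$ on compact sets. The same bound holds on the whole space up to the factor $L(1,\Phi,\Ad)^{-1/2}$. For almost all forms, the exponent on compact sets drops to $5/8$.
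\end{abstract}
\maketitle

\section{Introduction}

\subsection{Statement of the results}
The sup-norm of a high-energy eigenfunction of the Laplacian measures how strongly the corresponding quantum state can concentrate. On a locally symmetric space $X$, P.~Sarnak \cite{Sa} showed that an $L^2$-normalized joint eigenfunction of the invariant differential operators, of Laplace eigenvalue $\lambda$, is $O(\lambda^{(\dim X-\operatorname{rank}X)/4})$ on compact sets. If $X$ is arithmetic and the eigenfunction also diagonalizes the Hecke operators, one expects to save a power of $\lambda$. The model result is due to H.~Iwaniec and P.~Sarnak \cite{IS}, who lowered the exponent from $1/4$ to $5/24$ on the whole modular surface, cusp included. In higher rank, savings on compact sets were obtained by V.~Blomer and A.~Pohl \cite{BP}, by V.~Blomer and P.~Maga \cite{BM} and by S.~Marshall \cite{Ma1}.

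This paper is concerned with
\[
X=SL_3(\Z)\backslash SL_3(\R)/SO_3(\R),
\]
for which Sarnak's exponent is $3/4$. R.~Holowinsky, K.~Nowland, G.~Ricotta and E.~Royer \cite{HNRR} proved the bound $\lambda^{3/4-1/76+\epsilon}$ on compact sets, for tempered forms whose type $(\nu_1,\nu_2)$ satisfies $|\nu_1-\nu_2|\ll1$. We remove both hypotheses and replace $1/76$ by $3/40$.

\begin{theoint}\label{thA}
Let $\Phi$ be an $L^2$-normalized Hecke--Maass cusp form on $X$ of Laplace eigenvalue $\lambda$, and let $C\subset X$ be compact. For every $\epsilon>0$,
\[
\|\Phi_{|C}\|_\infty\ll_{C,\epsilon}\lambda^{27/40+\epsilon}.
\]
\end{theoint}

The restriction to a compact set can be removed too, with the same exponent.

\begin{theoint}\label{thB}
For $\Phi$ as in Theorem \ref{thA} and every $\epsilon>0$,
\[
\|\Phi\|_\infty\ll_\epsilon\lambda^{27/40+\epsilon}L(1,\Phi,\Ad)^{-1/2}.
\]
In particular, $\|\Phi\|_\infty\ll_\epsilon\lambda^{27/40+\epsilon}$ if $\Phi$ is self-dual.
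\end{theoint}

Up to scalars, there are $\asymp T^5$ Hecke--Maass cusp forms with $\lambda\le T^2$, see \cite{Mi}. For most of them we can say more.

\begin{theoint}\label{thC}
Fix $\epsilon>0$ and a compact set $C\subset X$. All but $o(T^5)$ of the $L^2$-normalized Hecke--Maass cusp forms with $\lambda\le T^2$ satisfy
\[
\|\Phi_{|C}\|_\infty\le\lambda^{5/8+\epsilon}\qquad\text{and}\qquad\|\Phi\|_\infty\le\lambda^{27/40+\epsilon}.
\]
\end{theoint}

Let us compare these statements with other work. N.~Gillman \cite{Gi} made the saving of \cite{BM} explicit for $PGL(n)$. V.~Blomer, G.~Harcos and P.~Maga \cite{BHM} proved the global bound $\lambda^{39/40+\epsilon}$ for tempered forms whose first Fourier coefficient is $1$. Such a form has $L^2$-norm $\asymp L(1,\Phi,\Ad)^{1/2}$, so Theorem \ref{thB} replaces their exponent $39/40$ by $27/40$. By work of F.~Brumley and N.~Templier \cite{BT}, the global exponent for self-dual forms is at least $3/8$.

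Our results fall short of the bound $\lambda^\epsilon$ that one may hope for on compact sets, and we do not reach $5/8$ for every form. Inequality \eqref{eq_individual} gives the exponent $5/8$ whenever the Hecke eigenvalues satisfy $\sum_{L\le p\le 2L}|a_\Phi(p)|\gg L^{1-\epsilon}$ with $L=\lambda^{1/4}$, but we cannot prove this lower bound for an individual form. Nor do we remove the factor $L(1,\Phi,\Ad)^{-1/2}$ in general, since a Landau--Siegel zero has not been excluded.

As in \cite{IS} and \cite{HNRR}, we use an amplified pre-trace formula. Write $T=\lambda^{1/2}$. For an amplifier built on the primes of size $L$, the identity contributes $T^3/L$ to the bound for $|\Phi(z)|^2$, and the matrices in general position contribute $T^{3/2}L^4$. These terms balance at $L=T^{3/10}$, which gives $27/40$. This exponent is therefore the counterpart of $5/24$. Our task is to show that the matrices close to $SO_3(\R)$ or to a wall of the Weyl chamber, where the kernel is much larger, contribute no more.

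We count them in two ways. Very close to $SO_3(\R)$ we fix the first column and exploit the congruences satisfied by the minors, as in \cite{BP,BM,HNRR}. The remaining columns are then controlled by a determinant argument on short arcs, in the tradition of V.~Jarn\'ik \cite{Ja}. Further away we count spectrally, as one does for the equidistribution of Hecke points \cite{COU}, with a positive definite majorant concentrated along the walls. Both counts are uniform in $z$ up to height $L$. Above that height no amplifier is needed, because Rankin--Selberg theory shows that $\Phi$ has little mass there.

\subsection{Organization of the paper}
Section \ref{sec_back} collects the facts on lattices and on the spectrum of $X$ that we need. The amplifier is built in Section \ref{sec_Hecke} and the two test functions in Section \ref{sec_test}. Section \ref{sec_first} reduces the problem to a count of matrices, which is carried out in Section \ref{sec_count}. The theorems are deduced in Section \ref{sec_end}.

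\begin{notations}
Throughout, $T\ge\lambda^{1/2}$ is a sufficiently large real number and $L$ is either $T^{3/10}$ or $T^{1/2}$. The letters $p$ and $q$ denote primes in $[L,2L]$, possibly equal. The positive numbers $\epsilon$ and $A$ are arbitrarily small and arbitrarily large, and may change at each occurrence. Implied constants may depend on them. They depend on the point $z$ only when we say that $z$ lies in $C$, and then only through $C$.
\end{notations}

\section{Background on $SL_3(\R)$ and on lattices}\label{sec_back}

\subsection{Distances and heights}
Put $G=SL_3(\R)$, $K=SO_3(\R)$ and $\Gamma=SL_3(\Z)$. Functions on $G$ are extended to matrices of positive determinant by invariance under positive scalars. If $g\in G$ has singular values $e^{h_1}\ge e^{h_2}\ge e^{h_3}$, set
\[
d(g)=h_1-h_3,\qquad w(g)=\min(h_1-h_2,h_2-h_3).
\]
These measure the distance to $K$ and to the walls. Since $d(g)=\log(\|g\|\|g^{-1}\|)$, we have $d(g^{-1})=d(g)$ and $d(gg')\le d(g)+d(g')$.

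To $z\in G$ we attach the unimodular lattice $\Lambda=z^{-1}\Z^3$, with successive minima $\ell_1\le\ell_2\le\ell_3$. Then $\ell_1\ell_2\ell_3\asymp1$, and the minima $\ell_i^*$ of the dual lattice satisfy $\ell_i^*\asymp1/\ell_{4-i}$. The \emph{height} of $z$ is
\[
H=\max\bigl(1,\ell_1^{-3},(\ell_1^*)^{-3}\bigr).
\]
The involution $z\mapsto{}^tz^{-1}$ exchanges $\Lambda$ with its dual and $\Phi$ with the dual form $\tilde\Phi$. It preserves $H$, $\lambda$, $L(1,\Phi,\Ad)$ and the moduli of the Hecke eigenvalues. We may therefore always assume $\ell_1\le\ell_1^*$, which implies $\ell_2\gg1$. With $y_1=\ell_2/\ell_1$, $y_2=\ell_3/\ell_2$ and $y_3=y_1y_2$, we get
\begin{equation}\label{eq_y}
H\asymp\ell_1^{-3}\asymp y_1y_3,\qquad y_2\ll y_1\le y_3,\qquad y_2\ll H^{1/3},\qquad y_3\ll H^{2/3}.
\end{equation}

Fix a reduced basis $\be_1,\be_2,\be_3$ of $\Lambda$, so that $|\be_1|=\ell_1$ and $|\sum c_i\be_i|\asymp\sum|c_i|\ell_i$. In this basis, the $(i,j)$ entry of an endomorphism of $\Lambda$ of norm $O(x)$ is an integer of size $O(x\ell_j/\ell_i)$. For $x\ll1$, the number of such endomorphisms is thus $O(Y(x))$, where
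\begin{equation}\label{eq_Y}
Y(x):=(1+xy_1)(1+xy_2)(1+xy_3)\ll1+x^2y_3^2.
\end{equation}

\subsection{The spectrum of $X$}
The degenerate Eisenstein series is
\[
E(z,s)=\frac1{2\zeta(3s)}\sum_{v\in\Lambda\setminus\{0\}}|v|^{-3s}\qquad(\Re s>1).
\]
We write $\int\cdots\,d\varpi$ for the spectral decomposition of $L^2(X)$ into Hecke eigenfunctions $\varpi$, see \cite[\S10.13]{Go} and \cite{Mi}. It has three parts:
\begin{itemize}
\item the constant function;
\item the \emph{degenerate} part, formed by the $E(\cdot,1/2+it)$ with a constant multiple of the measure $dt$;
\item the \emph{generic} part, formed by the cusp forms, the minimal Eisenstein series, and the Eisenstein series induced from cusp forms for $SL_2(\Z)$.
\end{itemize}
Each $\varpi$ has a Laplace eigenvalue $\lambda_\varpi\ge0$ and a positive definite spherical function $\varphi_\varpi$. The Langlands parameter $\mu=(\mu_1,\mu_2,\mu_3)$ of $\Phi$ satisfies $|\Re\mu_i|\le1/2$ and $|\mu|\ll T$. By \cite[Corollary 2]{Br} or \cite[Theorem 2]{Li1}, for fixed $s>1$,
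\begin{equation}\label{eq_Li}
L(s,\Phi\times\tilde\Phi)\ll_s(1+\lambda)^\epsilon,\qquad L(1,\Phi,\Ad)\ll(1+\lambda)^\epsilon,
\end{equation}
and the same holds for cusp forms on $GL(2)$.

\begin{lemma}\label{lem_Epstein}
For real $t$, we have $|E(z,1/2+it)|^2\ll H+(1+|t|)^{3/2}$.
\end{lemma}

\begin{proof}
The function $\pi^{-3s/2}\Gamma(3s/2)\sum_{v\ne0}|v|^{-3s}$ is invariant under $(s,\Lambda)\mapsto(1-s,\Lambda^*)$. Its only poles are at $0$ and $1$, with residues independent of $\Lambda$. The usual contour shift \cite[\S5.2]{IK}, together with $\zeta(3/2+3it)\gg1$, gives
\[
E(z,1/2+it)\ll1+\sum_{\Lambda'\in\{\Lambda,\Lambda^*\}}\ \sum_{v\in\Lambda'\setminus\{0\}}|v|^{-3/2}\Bigl(1+\frac{|v|^2}{1+|t|}\Bigr)^{-A}.
\]
Each of the two lattices has $O(H^{1/3}(r+r^2)+r^3)$ non-zero vectors of length at most $r$, and none if $r<H^{-1/3}$. The sum is therefore $O(H^{1/2}+H^{1/3}(1+|t|)^{1/4}+(1+|t|)^{3/4})$. The middle term is a weighted geometric mean of the other two.
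\end{proof}

\begin{lemma}\label{lem_mass}
For fixed $s>1$,
\[
\int_X|\Phi(x)|^2E(x,s)\,dx\ll_s\frac{T^{3(s-1)+\epsilon}}{L(1,\Phi,\Ad)}.
\]
\end{lemma}

\begin{proof}
Unfold the integral \cite[\S7.4]{Go}, apply Stade's formula \cite[Proposition 2]{Bl}, and use the residue at $s=1$ to impose $\|\Phi\|_2=1$. Up to a factor depending only on $s$, the result is
\[
\frac{L(s,\Phi\times\tilde\Phi)}{L(1,\Phi,\Ad)}\prod_{i,j=1}^3\frac{\Gamma((s+\mu_i+\overline{\mu_j})/2)}{\Gamma((1+\mu_i+\overline{\mu_j})/2)}.
\]
The three quotients with $i=j$ are bounded. By Stirling's formula, the other six are $O(T^{(s-1)/2})$. Now apply \eqref{eq_Li}.
\end{proof}

\section{The Hecke algebra}\label{sec_Hecke}

\subsection{Linearizations of Hecke operators}
For positive integers $m,n$, let $\cM_{m,n}=\Gamma\diag(1,m,mn)\Gamma$. Its elements have determinant $m^2n$, and their $2\times2$ minors are divisible by $m$. The elements of
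\[
\cM_{m,n}(z)=z^{-1}\cM_{m,n}z
\]
are endomorphisms of $\Lambda$. Let $s_\varpi(m,n)$ be the eigenvalue of $\varpi$ under the operator
\[
f\longmapsto\frac1{mn}\sum_{\gamma\in\Gamma\backslash\cM_{m,n}}f(\gamma\,\cdot).
\]
Then $a_\varpi(p):=s_\varpi(1,p)$ is the usual Hecke eigenvalue, $s_\varpi(n,m)=\overline{s_\varpi(m,n)}$, and
\begin{align}
s_\varpi(p,q)&=\overline{a_\varpi(p)}a_\varpi(q)-\mathbf 1_{p=q}(1+p^{-1}+p^{-2}),\label{eq_H1}\\
s_\varpi(pq,pq)&=s_\varpi(p,p)s_\varpi(q,q)\qquad(p\ne q),\label{eq_H2}\\
s_\varpi(p^2,p^2)&=|a_\varpi(p)|^4+O(1+|a_\varpi(p)|^3).\label{eq_H3}
\end{align}
The first identity is in \cite[\S4.1]{HNRR} and the second is multiplicativity. For the third, the left-hand side is the Hall--Littlewood polynomial $P_{(4,2,0)}(\,\cdot\,;1/p)$ in the Satake parameters \cite[Chapter V, \S3]{Mac}. In terms of the elementary symmetric functions $e_1=a_\varpi(p)$, $e_2=\overline{a_\varpi(p)}$, $e_3=1$, it equals $e_1^2e_2^2$ plus a combination of $e_1^3$, $e_2^3$, $e_1e_2$ and $1$ with bounded coefficients.

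Put $B_\varpi=\sum_p(1+|a_\varpi(p)|^2)$. These relations and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq_sumS}
\sum_{p,q}|s_\varpi(p,q)|\ll LB_\varpi,\qquad\sum_{p,q}|s_\varpi(pq,pq)|\ll B_\varpi^2.
\end{equation}
We have $a_\varpi(p)\ll p$ for the constant function, $a_\varpi(p)\ll p^{1/2}$ on the degenerate spectrum, and $|a_\varpi(p)|\le3$ for minimal Eisenstein series. For a series induced from a $GL(2)$ cusp form $u$, we have $|a_\varpi(p)|\le1+|a_u(p)|$. With \eqref{eq_Li}, this yields
\begin{equation}\label{eq_B}
B_\varpi\ll\begin{cases}
L^3&\text{if $\varpi$ is constant,}\\
L^2&\text{if $\varpi$ is degenerate,}\\
L^{1+\epsilon}(1+\lambda_\varpi)^\epsilon&\text{if $\varpi$ is generic.}
\end{cases}
\end{equation}

\subsection{Constructing an amplifier}
We use the two halves of the amplifier of \cite{HNRR} separately, with bounded coefficients. Choose $x_p$ of modulus $1$ with $x_pa_\Phi(p)=|a_\Phi(p)|$. Let $\mathcal P$ be the set of $p$ such that $|a_\Phi(p)|\le1/2$, and put
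\[
A_1(\varpi)=\sum_px_pa_\varpi(p),\qquad A_2(\varpi)=\sum_{p\in\mathcal P}s_\varpi(p,p).
\]
Since $s_\Phi(p,p)\le-3/4$ for $p\in\mathcal P$,
\begin{equation}\label{eq_lower}
|A_1(\Phi)|+|A_2(\Phi)|\gg L/\log L.
\end{equation}
By \eqref{eq_H1} and \eqref{eq_H3}, we have $s_\varpi(p,p)^2\le2s_\varpi(p^2,p^2)+O(1)$. Hence, uniformly in $\varpi$,
\begin{equation}\label{eq_squares}
\begin{split}
|A_1(\varpi)|^2&=\sum_{p,q}\overline{x_p}x_qs_\varpi(p,q)+O(L),\\
|A_2(\varpi)|^2&\le\sum_{p,q\in\mathcal P}(1+\mathbf 1_{p=q})s_\varpi(pq,pq)+O(L).
\end{split}
\end{equation}

\section{Test functions in the pre-trace formula}\label{sec_test}

For a bi-$K$-invariant $F\in C_c^\infty(G)$, let $\cH(F)(\varpi)=\int_GF(g)\varphi_\varpi(g)\,dg$ be its spherical transform. The pre-trace formula, with a Hecke operator inserted, reads
\begin{equation}\label{eq_pretrace}
\frac1{mn}\sum_{\gamma\in\cM_{m,n}(z)}F(\gamma)=\int\cH(F)(\varpi)\,\overline{s_\varpi(m,n)}\,|\varpi(z)|^2\,d\varpi.
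\end{equation}
We apply it to one function in order to isolate $\Phi$, and to another in order to count matrices.

\subsection{A test function which detects $\Phi$}
We need the following estimate of X.~Li \cite[Theorem 1.1]{Li2}. For $g$ in a fixed compact set, with singular values $e^{h_i}$, and for every purely imaginary parameter $\nu=(\nu_1,\nu_2,\nu_3)$ of sum zero,
\begin{equation}\label{eq_spherical}
\varphi_\nu(g)\ll\sum_{\tau\in S_3}\prod_{i<j}\bigl(1+|h_i-h_j|\,|\nu_{\tau(i)}-\nu_{\tau(j)}|\bigr)^{-1/2}.
\end{equation}
For $\nu$ in a closed regular cone, this is due to S.~Marshall \cite[Theorem 1.3]{Ma2}.

\begin{proposition}\label{prop_k}
There is a bi-$K$-invariant $k_0\in C_c^\infty(G)$, supported in $d\le1/2$, with $|\cH(k_0)(\Phi)|\gg1$ and with the following property. Put $k=k_0*k_0^*$, where $k_0^*(g)=\overline{k_0(g^{-1})}$. Then $k$ is supported in $d\le1$, we have $\cH(k)=|\cH(k_0)|^2$ on the spectrum of $X$, and
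\begin{equation}\label{eq_k}
k(g)\ll T^3(1+Tw(g))^{-1/2}(1+Td(g))^{-1}.
\end{equation}
\end{proposition}

\begin{proof}
Let $f$ be the Fourier--Laplace transform of a fixed smooth function of integral $1$ and small support on the traceless diagonal matrices. Put
\[
f_j(\nu)=\sum_{\tau\in S_3}f(\tau\nu-\mu)^j\qquad(1\le j\le6).
\]
The $f_j(\mu)$ are the first six power sums of six complex numbers, one of which is $1$. By Newton's identities, $|f_j(\mu)|\gg1$ for some $j$. By the Paley--Wiener theorem \cite{Ga}, this $f_j$ equals $\cH(k_0)$ for some $k_0$ supported in $d\le1/2$. The formula for $\cH(k)$ follows from $\varphi_\varpi(g^{-1})=\overline{\varphi_\varpi(g)}$.

By spherical inversion,
\[
k(g)\ll\int_{\Re\nu=0}|f_j(\nu)|^2|\varphi_\nu(g)|\prod_{i<i'}|\nu_i-\nu_{i'}|\,|d\nu|.
\]
For $h\ge0$, the function $x\mapsto x(1+hx)^{-1/2}$ is increasing on $[0,\infty)$. By \eqref{eq_spherical}, the integrand is therefore
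\[
\ll|f_j(\nu)|^2(T+|\nu|)^3\prod_{i<i'}\bigl(1+T|h_i-h_{i'}|\bigr)^{-1/2}.
\]
The function $f_j$ decays rapidly away from the orbit of $\mu$. The three numbers $|h_i-h_{i'}|$ are $w(g)$, $d(g)-w(g)\ge d(g)/2$ and $d(g)$. This proves \eqref{eq_k}.
\end{proof}

\subsection{A majorant along the walls}
Let $\Delta$ be the non-negative Laplacian on $G/K$.

\begin{proposition}\label{prop_F}
Let $0<\sigma\le1$. There is a non-negative bi-$K$-invariant $F_\sigma\in C_c^\infty(G)$, of integral $1$ and supported in $d\ll1$, such that:
\begin{enumerate}
\item[(a)] $F_\sigma(g)\ll\sigma^{-2}(\sigma+d(g))^{-2}$ and $\Delta F_\sigma(g)\ll\sigma^{-7}$ for all $g$;
\item[(b)] $F_\sigma(g)\gg\sigma^{-2}(\sigma+d(g))^{-2}$ if $w(g)\le\sigma$ and $d(g)\le1$;
\item[(c)] $\cH(F_\sigma)\ge0$ on the spectrum of $X$;
\item[(d)] $\cH(F_\sigma)(E(\cdot,1/2+it))\ll(1+|t|)^{-1/2}(1+\sigma|t|)^{-A}$.
\end{enumerate}
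\end{proposition}

\begin{proof}
Let $\psi\ge0$ be a smooth cut-off function of $(h_1^2+h_2^2+h_3^2)/\sigma^2$, normalized to have integral $1$ on $G$. We arrange that $\psi$ is supported in $d\ll\sigma$ and that $\psi\asymp\sigma^{-5}$ on $d\le2\sigma$. Note that $\psi(g^{-1})=\psi(g)$ and $\Delta^j\psi\ll_j\sigma^{-5-2j}$. With $b_r=\diag(e^{2r},e^{-r},e^{-r})$, define
\[
F_\sigma(g)=\int_{-1}^1(1-|r|)\int_G\psi(x)\psi(g^{-1}xb_r)\,dx\,dr.
\]
This is the convolution of $\psi$, a probability measure on the group $\{b_r\}$, and $\psi$ again. The assertions on the integral, the support and $\Delta F_\sigma$ follow. Moreover
\begin{equation}\label{eq_HF}
\cH(F_\sigma)(\varpi)=\cH(\psi)(\varpi)^2\int_0^1\!\!\int_0^1\varphi_\varpi(b_{r-r'})\,dr\,dr'.
\end{equation}
Since $\cH(\psi)(\varpi)$ is real and $\varphi_\varpi$ is positive definite, (c) follows.

Write $x=\exp(S)\kappa$ with $S$ symmetric and traceless and $\kappa\in K$. Let $u\in S^2$ be the first column of $\kappa$, so that
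\[
\kappa\, b_r^2\,{}^t\kappa=e^{-2r}I+(e^{4r}-e^{-2r})\,u\,{}^tu.
\]
If the integrand does not vanish, then $S\ll\sigma$ and this matrix is $g\,{}^tg+O(\sigma)$. This forces $3|r|=d(g)+O(\sigma)$. For each such $r$, it confines $u$ to a set of measure $O(\sigma^2(\sigma+d(g))^{-2})$. Hence
\[
F_\sigma(g)\ll\sigma^{-10}\cdot\sigma^5\cdot\sigma\cdot\sigma^2(\sigma+d(g))^{-2},
\]
which completes (a).

Under the hypotheses of (b), we can write $g=\kappa_0b_{r_0}g'$ with $\kappa_0\in K$, $3|r_0|\le d(g)$ and $d(g')\le\sigma$. Let $u_0$ be the first column of $\kappa_0$. If $c>0$ is a small enough constant, the conditions
\[
\|S\|\le c\sigma,\qquad|r-r_0|\le c\sigma,\qquad|u-u_0|\le c\sigma/(\sigma+d(g))
\]
imply $d(x)\le2\sigma$ and $d((\kappa_0b_{r_0})^{-1}xb_r)\le\sigma$, hence $d(g^{-1}xb_r)\le2\sigma$. Integration over this region gives (b).

Finally, let $\varpi=E(\cdot,s)$ with $s=1/2+it$, so that $\lambda_\varpi\asymp1+t^2$. Repeated application of $\Delta$ gives $\cH(\psi)(\varpi)\ll(1+\sigma|t|)^{-A}$. We also have
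\[
\varphi_\varpi(b_r)=\int_{S^2}|b_r^{-1}u|^{-3s}\,du=\int_0^1\bigl(e^{-4r}x^2+e^{2r}(1-x^2)\bigr)^{-3s/2}\,dx,
\]
where $du$ is the invariant probability measure. For $|r|\le1$, the derivative of the phase has size $|tr|x$ and is monotonic on a bounded number of intervals. The first derivative test on $x\ge|tr|^{-1/2}$ gives $\varphi_\varpi(b_r)\ll(1+|tr|)^{-1/2}$. Inserting this in \eqref{eq_HF} proves (d).
\end{proof}

\section{First estimate for the geometric side of the amplified pre-trace formula}\label{sec_first}

Define
\[
K_{m,n}(z)=\sum_{\gamma\in\cM_{m,n}(z)}|k(\gamma)|.
\]

\begin{proposition}\label{prop_first}
For every $z$,
\begin{align*}
|A_1(\Phi)\Phi(z)|^2&\ll LK_{1,1}(z)+L^{-2}\sum_{p,q}K_{p,q}(z),\\
|A_2(\Phi)\Phi(z)|^2&\ll LK_{1,1}(z)+L^{-4}\sum_{p,q}K_{pq,pq}(z).
\end{align*}
\end{proposition}

\begin{proof}
Integrate \eqref{eq_squares} against the non-negative measure $\cH(k)(\varpi)|\varpi(z)|^2d\varpi$. On the left keep only $\varpi=\Phi$, and on the right apply \eqref{eq_pretrace}.
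\end{proof}

Let $M_{m,n}(\eta,\delta)$ be the number of $\gamma\in\cM_{m,n}(z)$ with $w(\gamma)\le\eta$ and $d(\gamma)\le\delta$. We abbreviate $M_{m,n}(\delta)=M_{m,n}(\delta,\delta)$, in which the condition on $w$ is redundant. By \eqref{eq_k},
\begin{equation}\label{eq_dyadic}
K_{m,n}(z)\ll\sum_{1/T\le\eta\le\delta\le1}\frac{T^3}{(T\eta)^{1/2}\,T\delta}\,M_{m,n}(\eta,\delta),
\end{equation}
where $\eta$ and $\delta$ run over powers of $2$.

\section{The counting lemma}\label{sec_count}

The aim of this section is the following result.

\begin{proposition}\label{prop_count}
Let $0<\eta\le\delta\le1$. If $H\le L$, then
\begin{align}
\sum_{p,q}M_{pq,pq}(\eta,\delta)&\ll L^\epsilon\bigl(L^5+L^{25/3}\delta+L^{10}\eta^2\delta^2\bigr),\label{eq_c1}\\
\sum_{p,q}M_{p,q}(\eta,\delta)&\ll L^\epsilon\bigl(L^3+L^{19/3}\delta\bigr).\label{eq_c2}
\end{align}
If $z$ lies in $C$, then
\begin{equation}\label{eq_c3}
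\sum_{p,q}M_{p,q}(\eta,\delta)\ll L^\epsilon\bigl(L^3+L^5\delta+L^6\eta^2\delta^2\bigr).
\end{equation}
\end{proposition}

\subsection{Preliminary steps}
If $\gamma\in\cM_{m,n}(z)$ and $d(\gamma)\le\delta\ll1$, the vector $v=\gamma\be_1$ satisfies
\begin{equation}\label{eq_column}
|v|/\ell_1=(m^2n)^{1/3}(1+O(\delta)).
\end{equation}
When $m=n$, this says that $|v|/\ell_1$ is close to an integer. Such vectors are counted by a classical Fourier argument.

\begin{lemma}\label{lem_shell}
Let $U\ge H$ and $0<\vartheta\le1/2$. The number of $v\in\Lambda$ such that $|v|/\ell_1$ is of size $\asymp U$ and within $\vartheta$ of an integer is
\[
\ll\vartheta U^3H^{-1}+U^{5/2}H^{-1/2}.
\]
\end{lemma}

\begin{proof}
The lattice $\Lambda'=\ell_1^{-1}\Lambda$ has covolume $\asymp H$ and minima between $1$ and $y_3\ll U$. Its dual has minima $O(1)$, hence $O(H\Xi^3)$ points of length at most $\Xi$ for $\Xi\ge1/2$.

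Choose an integer $1\le J\le1/(2\vartheta)$ with $J\asymp\min(1/\vartheta,(U/H)^{1/2})$. Majorizing by the Fej\'er kernel, we see that the count is
\[
\ll\frac1J\sum_{0\le j<J}|S_j|,\qquad S_j=\sum_{v\in\Lambda'}V(|v|/U)e^{2\pi ij|v|},
\]
for a fixed non-negative $V\in C_c^\infty(0,\infty)$. We have $S_0\ll U^3/H$. For $j\ge1$, the Fourier transform of the summand at $\xi$ is
\[
\frac2{|\xi|}\int_0^\infty V(r/U)e^{2\pi ijr}\sin(2\pi|\xi|r)\,r\,dr.
\]
By partial integration, this is $O(U^2|\xi|^{-1}(1+U||\xi|-j|)^{-A})$ if $|\xi|\ge1/2$, and $O((Uj)^{-A})$ otherwise. Apply Poisson summation and sum first over $j$, then over $\xi$. This gives $\sum_{1\le j<J}|S_j|\ll U^2J^2$. The count is therefore $O(U^3/(HJ)+U^2J)$, as claimed.
\end{proof}

\subsection{The core of the proof: matrices with a given first column}

\begin{lemma}\label{lem_fibre}
Let $m,n\ge1$, $\rho=(m^2n)^{1/3}$ and $0<\delta\ll1/\rho$. Let $v\in\Lambda\setminus\{0\}$, let $D$ be the largest divisor of $m$ such that $v\in D\Lambda$, and put $N=Dn$. The fibre
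\[
\mathcal F=\{\gamma\in\cM_{m,n}(z):\ d(\gamma)\le\delta,\ \gamma\be_1=v\}
\]
satisfies
\begin{equation}\label{eq_f1}
|\mathcal F|\ll N^{1/2}\,Y(\rho\delta).
\end{equation}
There is an absolute constant $c_0>0$ such that, if $N\delta\le c_0$,
\begin{equation}\label{eq_f2}
|\mathcal F|\ll N^\epsilon\bigl(1+N^{1/2}\delta^{1/3}\bigr)Y(\rho\delta).
\end{equation}
\end{lemma}

\begin{proof}
Fix $\gamma_0\in\mathcal F$ and attach $u=\gamma_0^{-1}\gamma\in G$ to each $\gamma\in\mathcal F$. Then $u\be_1=\be_1$ and $d(u)\le2\delta$, so $u$ is within $O(\delta)$ of a rotation about $\be_1$. We identify this rotation with a point $\theta(u)$ of the unit circle. The map $\bar u$ induced on $\R^3/\R\be_1\cong\C$ has the form $x\mapsto\alpha x+\beta\bar x$, where
\begin{equation}\label{eq_ab}
\det\bar u=|\alpha|^2-|\beta|^2=1,\qquad\beta\ll\delta.
\end{equation}
We may take $\theta(u)=\alpha/|\alpha|$, and then $\alpha=\theta(u)+O(\delta^2)$. The determinant is a quadratic form of signature $(2,2)$ on the space of pairs $(\alpha,\beta)$. Let $\langle\cdot,\cdot\rangle$ be the symmetric bilinear form with $\langle x,x\rangle=\det x$.

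\emph{Integrality.} Write $v=cv_0$ with $c\ge1$ and $v_0$ primitive, so that $D=\gcd(c,m)$. Use bases of $\Lambda$ beginning with $\be_1$ in the source and with $v_0$ in the target. Each $\gamma\in\mathcal F$ then has matrix $\left(\begin{smallmatrix}c&*\\0&\gamma'\end{smallmatrix}\right)$ with $|\det\gamma'|=m^2n/c$. The entries of $c\gamma'$ are $2\times2$ minors of $\gamma$, so those of $\gamma'$ are divisible by $m/D$. Since $\bar u=\gamma_0'^{-1}\gamma'$, any integral linear combination $x$ of the maps $\bar u$ satisfies
\begin{equation}\label{eq_int}
\det x\in\frac{(m/D)^2c}{m^2n}\,\Z\subset\frac1N\,\Z.
\end{equation}
Consequently $2N\langle\cdot,\cdot\rangle$ takes integer values on such combinations.

\emph{Spacing.} Let $\mathcal U$ be a maximal set of elements $u$ whose points $\theta(u)$ are pairwise more than $c_1\delta$ apart, where $c_1$ is a large constant. If $\theta(u)=\theta(u')+O(\delta)$, the corresponding elements of $\mathcal F$ differ by an endomorphism of $\Lambda$ of norm $O(\rho\delta)$. Hence
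\[
|\mathcal F|\ll|\mathcal U|\,Y(\rho\delta).
\]
For distinct $u,u'\in\mathcal U$, \eqref{eq_ab} gives $0<\det(\bar u-\bar u')\ll|\theta(u)-\theta(u')|^2$. By \eqref{eq_int},
\begin{equation}\label{eq_spacing}
|\theta(u)-\theta(u')|\gg N^{-1/2}.
\end{equation}
This proves \eqref{eq_f1}.

\emph{Three points span a definite plane.} Assume now that $N\delta\le c_0$. Let $u_1,u_2,u_3\in\mathcal U$ be distinct. In a triangle inscribed in the unit circle, each altitude is half the product of the two adjacent sides. By \eqref{eq_spacing}, the triangle with vertices $\theta(u_i)$ has altitudes $\gg1/N$. For real $t_i$ of sum zero, it follows that $|\sum t_i\theta(u_i)|\gg N^{-1}\max|t_i|$. If $c_0$ is small, the $\alpha$-coordinate of $\sum t_i\bar u_i$ obeys the same lower bound, while the $\beta$-coordinate is $O(c_0N^{-1}\max|t_i|)$. Thus $x_2=\bar u_2-\bar u_1$ and $x_3=\bar u_3-\bar u_1$ span a plane $W$ on which $\det$ is positive definite. Its orthogonal complement $W^\perp$ is negative definite.

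\emph{Points on a short arc are coplanar.} Cut the circle into $O(1/\omega)$ arcs of length at most
\[
\omega=c_2\min(1,N^{-1/2}\delta^{-1/3}),
\]
with $c_2>0$ small. It suffices to show that each arc carries $O(N^\epsilon)$ elements of $\mathcal U$. We may assume that it carries three, say $u_1,u_2,u_3$. Let $u$ be any element on this arc and put $x=\bar u-\bar u_1$. After a rotation of the $\alpha$-plane, the coordinates $(\Re\alpha,\Im\alpha,\Re\beta,\Im\beta)$ of each of $x_2,x_3,x$ are
\[
\bigl(O(\omega^2+\delta^2),\ O(\omega),\ O(\delta),\ O(\delta)\bigr).
\]
By the Cauchy--Binet formula, the Gram determinant of $x_2,x_3,x$ is
\[
\ll(\omega^3\delta+\delta^2)^2\ll(c_2^6+c_0^4)N^{-3}.
\]
It lies in $(2N)^{-3}\Z$, so it vanishes when $c_0$ and $c_2$ are small. The component of $x$ in $W^\perp$ is then isotropic, hence zero. Thus $\bar u\in\bar u_1+W$.

\emph{Points on an ellipse.} All these $\bar u$ have determinant $1$ and the same component in $W^\perp$. Their components in $W$ therefore have the same determinant. Let $Q=(2N\langle x_i,x_j\rangle)_{i,j=2,3}$, a positive definite integral matrix with entries $O(N)$. The vector
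\[
\xi=(2N\langle\bar u,x_i\rangle)_{i=2,3}\in\Z^2
\]
determines $\bar u$, and ${}^t\xi\operatorname{adj}(Q)\,\xi$ is an integer of size $O(N^3)$ which does not depend on $u$. A positive definite integral binary form represents such an integer $O(N^\epsilon)$ times, uniformly in the form. This proves \eqref{eq_f2}.
\end{proof}

For $m=n=1$, there are $O(1)$ vectors $v$ satisfying \eqref{eq_column}. By \eqref{eq_f1} and \eqref{eq_Y},
\begin{equation}\label{eq_M11}
M_{1,1}(\delta)\ll1+\delta^2y_3^2\qquad(\delta\ll1).
\end{equation}

\subsection{A spectral count}

\begin{lemma}\label{lem_spectral}
If $H\le L$ and $0<\eta\le\delta\le1$, then
\begin{align}
\sum_{p,q}M_{pq,pq}(\eta,\delta)&\ll L^{10+\epsilon}(\eta+L^{-1})^2(\delta+L^{-1})^2,\label{eq_s1}\\
\sum_{p,q}M_{p,q}(\eta,\delta)&\ll L^{\epsilon}(L^6+L^5H^{4/3})(\eta+L^{-1/2})^2(\delta+L^{-1/2})^2.\label{eq_s2}
\end{align}
\end{lemma}

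\begin{proof}
Let $\max(\eta,1/L)\le\sigma\le1$. By Proposition \ref{prop_F}(b),
\begin{equation}\label{eq_major}
M_{m,n}(\eta,\delta)\ll\sigma^2(\sigma+\delta)^2\sum_{\gamma\in\cM_{m,n}(z)}F_\sigma(\gamma).
\end{equation}
By part (c), the measure $d\mathfrak m=\cH(F_\sigma)(\varpi)|\varpi(z)|^2d\varpi$ is non-negative. It gives mass $O(1)$ to the constant function. By part (d) and Lemma \ref{lem_Epstein}, the mass of the degenerate spectrum is
\[
I_1\ll\sigma^{-2}+\sigma^{-1/2}H.
\]
By \eqref{eq_pretrace}, part (a), \eqref{eq_M11} and a dyadic decomposition in $d(\gamma)$,
\[
\int d\mathfrak m=\sum_{\gamma\in\cM_{1,1}(z)}F_\sigma(\gamma)\ll L^\epsilon\sigma^{-2}(\sigma^{-2}+y_3^2).
\]
The same formula for $(1+\Delta)F_\sigma$ gives $\int(1+\lambda_\varpi)\,d\mathfrak m\ll L^{O(1)}$. By H\"older's inequality and \eqref{eq_y},
\[
I_2:=\int(1+\lambda_\varpi)^\epsilon\,d\mathfrak m\ll L^{O(\epsilon)}(\sigma^{-4}+\sigma^{-2}H^{4/3}).
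\]
Now \eqref{eq_pretrace}, \eqref{eq_sumS} and \eqref{eq_B} yield
\begin{align*}
\sum_{p,q}\ \sum_{\gamma\in\cM_{pq,pq}(z)}F_\sigma(\gamma)&\ll L^4\int B_\varpi^2\,d\mathfrak m\ll L^{10}+L^8I_1+L^{6+\epsilon}I_2,\\
\sum_{p,q}\ \sum_{\gamma\in\cM_{p,q}(z)}F_\sigma(\gamma)&\ll L^3\int B_\varpi\,d\mathfrak m\ll L^6+L^5I_1+L^{4+\epsilon}I_2.
\end{align*}
For $\sigma=\max(\eta,L^{-1})$, the first line is $O(L^{10+\epsilon})$. For $\sigma=\max(\eta,L^{-1/2})$, the second is $O(L^\epsilon(L^6+L^{21/4}H+L^5H^{4/3}))$, in which the middle term is a weighted geometric mean of the other two. We conclude by \eqref{eq_major}.
\end{proof}

\subsection{Proof of Proposition \ref{prop_count}}

\subsubsection*{Proof of \eqref{eq_c1}}
The right-hand side of \eqref{eq_s1} is $O(L^\epsilon(L^{10}\eta^2\delta^2+L^8\delta^2+L^6))$. This suffices if $\delta\ge L^{-7/3}$.

Assume $\delta<L^{-7/3}$. We drop the condition on $w$ and apply Lemma \ref{lem_fibre} with $m=n=\rho=pq$. Since $L^2\delta H^{1/3}\le1$, \eqref{eq_y} gives
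\begin{equation}\label{eq_Ybound}
Y:=Y(L^2\delta)\ll1+L^2\delta H^{2/3}+L^4\delta^2H\ll1+L^2\delta H^{2/3}\ll H.
\end{equation}
We sort the triples $(p,q,v)$ satisfying \eqref{eq_column} by the divisor $D$ of $pq$.

If $D=1$, then $|v|/\ell_1=pq+O(L^2\delta)$, so $v$ determines $pq$. By Lemma \ref{lem_shell} with $U=L^2$, there are $O(L^8\delta H^{-1}+L^5H^{-1/2})$ triples. By \eqref{eq_Ybound}, the product of this number with $Y$ is
\[
\ll L^8\delta+L^5+L^7\delta H^{1/6}\ll L^5+L^8\delta.
\]
Here $N=pq$ and $N\delta\ll L^{-1/3}$, so \eqref{eq_f2} applies. The contribution is
\[
\ll L^\epsilon(L^5+L^8\delta)(1+L\delta^{1/3})\ll L^\epsilon(L^5+L^{25/3}\delta),
\]
because $L^6\delta^{1/3}=(L^5)^{2/3}(L^8\delta)^{1/3}$ and $L\delta^{1/3}\le L^{2/9}$.

If $D$ is prime, say $D=p$, then $v=pv'$ with $|v'|/\ell_1=q+O(L\delta)$. By Lemma \ref{lem_shell} with $U=L$, there are $O(L^{5/2})$ pairs $(q,v')$, hence $O(L^{7/2})$ triples. By \eqref{eq_f1} with $N\asymp L^3$, the contribution is $\ll L^5Y\ll L^5+L^{23/3}\delta$.

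If $D=pq$, then $v/(pq)$ is a lattice vector of length $O(\ell_1)$. There are $O(L^2)$ triples, and by \eqref{eq_f1} they contribute $O(L^4Y)$. This proves \eqref{eq_c1}.

\subsubsection*{Proof of \eqref{eq_c2}}
Since $H\le L$, the right-hand side of \eqref{eq_s2} is $O(L^{19/3+\epsilon}(\delta^4+L^{-2}))$. This suffices if $\delta\ge L^{-2}$.

Assume $\delta<L^{-2}$, so that $Y(L\delta)\ll1$. We apply Lemma \ref{lem_fibre} with $(m,n)=(p,q)$. If $D=p$, then $|v/p|\ll\ell_1$. There are $O(L^2)$ triples $(p,q,v)$, and by \eqref{eq_f1} they contribute $O(L^3)$.

If $D=1$, there are $O(L^3)$ vectors $v$ of length $O(L\ell_1)$. For each of them, \eqref{eq_column} leaves $O(1+L^3\delta)$ values for the integer $p^2q$. By \eqref{eq_f2}, each fibre has $O(L^\epsilon)$ elements. The total is $O(L^\epsilon(L^3+L^6\delta))$, which proves \eqref{eq_c2}.

\subsubsection*{Proof of \eqref{eq_c3}}
Now $H\ll1$, and \eqref{eq_s2} gives the bound $O(L^\epsilon(L^6\eta^2\delta^2+L^5\delta^2+L^4))$. This suffices if $\delta\ge c_0/(2L)$. By monotonicity in $\delta$, it remains to prove
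\begin{equation}\label{eq_goal}
\sum_{p,q}M_{p,q}(\delta)\ll L^{5+\epsilon}\delta\qquad\text{for }L^{-2}\le\delta\le c_0/(2L).
\end{equation}

We first count the triples $(p,q,v)$ satisfying \eqref{eq_column}. Cut $\R$ into consecutive intervals of length $L^{-2}$. Let $\alpha_i$ be the number of $v$ with $|v|\asymp L$ and $\log(|v|/\ell_1)$ in the $i$-th interval. Let $\beta_i$ be the number of $(p,q)$ with $\frac13\log(p^2q)$ in that interval. We use two known bounds.
\begin{itemize}
\item A quadratic form of signature $(3,3)$ takes a value $O(1)$ at $O(L^4)$ integer vectors of length $O(L)$, uniformly in compact families of forms \cite[Theorem 2.3]{EMM}. Applied to $|v|^2-|v'|^2$, this gives $\sum\alpha_i^2\ll L^4$.
\item There are $O(L^2\log L)$ quadruples of integers $a,a',b,b'\in[L,2L]$ with $(a/a')^2=b'/b+O(L^{-2})$ \cite[Lemma 1]{FI}. This gives $\sum\beta_i^2\ll L^{2+\epsilon}$.
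\end{itemize}
By the Cauchy--Schwarz inequality, the number of triples is at most
\begin{equation}\label{eq_triples}
\sum_{|i-j|\ll L^2\delta}\alpha_i\beta_j\ll L^{5+\epsilon}\delta.
\end{equation}

The map $\gamma\mapsto\gamma^\vee=pq\gamma^{-1}$ is a bijection from $\cM_{p,q}(z)$ to $\cM_{q,p}(z)$ which preserves $d$. As in the proof of \eqref{eq_c2}, only $O(L^3)$ of our matrices satisfy $\gamma\be_1\in p\Lambda$. The same bound then holds for those with $\gamma^\vee\be_1\in q\Lambda$. Let $\gamma$ be of neither kind, and put $v=\gamma\be_1$. Every $\gamma_1$ in the fibre of $\gamma$ has rank one modulo $p$. Hence $\gamma_1\Lambda$ is a sublattice of index $q$ in $\Lambda'=\Z v+p\Lambda$.

If $\gamma_1\Lambda=\gamma\Lambda$ for all $\gamma_1$ in the fibre, then the fibre has at most $M_{1,1}(2\delta)\ll1$ elements. By \eqref{eq_triples}, there are $O(L^{5+\epsilon}\delta)$ such $\gamma$.

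Otherwise choose $\gamma_1$ with $\gamma_1\Lambda\ne\gamma\Lambda$ and put $u=\gamma^{-1}\gamma_1$. As $q$ is prime, $\gamma^{-1}\Lambda'=\Lambda+u\Lambda$, and this lattice contains $\Lambda$ with index $q$. Thus $qu$ is an endomorphism of $\Lambda$. It lies within $O(1)$ of $q$ times a rotation about $\be_1$, so there are $O(L^2)$ possible pairs $(q,u)$. Fix one. The vector
\[
\gamma^\vee\be_1=q\gamma^{-1}(p\be_1)
\]
has length $O(L)$ and lies in $q(\Lambda+u\Lambda)$, which is a union of $q$ cosets of $q\Lambda$. It therefore takes $O(L)$ values. For each value, \eqref{eq_column} applied to $\gamma^\vee$ leaves $O(1)$ choices for $p$. Then \eqref{eq_f2} leaves $O(L^\epsilon(1+L^{1/2}\delta^{1/3}))$ choices for $\gamma^\vee$. The total is
\[
\ll L^{3+\epsilon}(1+L^{1/2}\delta^{1/3})\ll L^{5+\epsilon}\delta,
\]
since $\delta\ge L^{-2}$. This proves \eqref{eq_goal} and Proposition \ref{prop_count}.\qed

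\section{End of the proofs of Theorems \ref{thA}, \ref{thB} and \ref{thC}}\label{sec_end}

\subsection{Bounding $K_{m,n}(z)$}

\begin{proposition}\label{prop_K11}
For every $z$,
\[
K_{1,1}(z)\ll T^\epsilon\bigl(T^3+T^{5/2}H+T^{3/2}H^{4/3}\bigr).
\]
\end{proposition}

\begin{proof}
By \eqref{eq_dyadic} and \eqref{eq_M11}, we have $K_{1,1}(z)\ll T^\epsilon(T^3+T^2y_3^2)$. As $y_3^2\asymp Hy_2$, this suffices if $y_2\le T^{1/2}$.

Assume $y_2>T^{1/2}$, so that $y_1\gg T^{1/2}$ and $y_3\gg T$. Let $1/T\le\eta\le\delta\le1$, and let $\gamma$ be counted by $M_{1,1}(\eta,\delta)$. In the reduced basis, its entries below the diagonal are integers of size $O(T^{-1/2})$, so they vanish. In the associated Gram--Schmidt orthonormal basis, $\gamma$ is therefore a diagonal matrix of signs times
\[
n=\begin{pmatrix}1&x_1&x_3\\&1&x_2\\&&1\end{pmatrix}.
\]
Fix the signs. Then $x_1$ and $x_2$ lie in arithmetic progressions of steps $\asymp1/y_1$ and $\asymp1/y_2$. Once they are chosen, $x_3$ lies in a progression of step $\asymp1/y_3$. The trace of ${}^tnn$ gives
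\begin{equation}\label{eq_trace}
x_1^2+x_2^2+x_3^2=\sum_i(e^{2h_i}-1-2h_i)\ll\delta^2.
\end{equation}
The upper left $2\times2$ block of ${}^tnn$ has eigenvalues $e^{\pm2r}$, where $r\ge0$ depends only on $x_1$. By interlacing, $h_1\ge r\ge h_2\ge-r\ge h_3$. Since $w(\gamma)\le\eta$, the vector $(h_i)$ is within $O(\eta)$ of $(r,r,-2r)$ or of $(2r,-r,-r)$. The sum in \eqref{eq_trace} has gradient $O(\delta)$ in this region. Given $x_1$ and $x_2$, the number $x_3^2$ thus lies in one of two intervals of length $O(\eta\delta)$. As $\sqrt{\eta\delta}\,y_3\gg1$, we obtain
\[
M_{1,1}(\eta,\delta)\ll(1+\delta y_1)(1+\delta y_2)\sqrt{\eta\delta}\,y_3.
\]
Each term of \eqref{eq_dyadic} is then $\ll T^{3/2}y_3(T^{1/2}+y_3)\ll T^{3/2}H^{4/3}$.
\end{proof}

\begin{proposition}\label{prop_Kmn}
If $L=T^{3/10}$ and $H\le L$, then
\[
\sum_{p,q}K_{pq,pq}(z)\ll L^5T^{3+\epsilon},\qquad\sum_{p,q}K_{p,q}(z)\ll L^3T^{3+\epsilon}.
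\]
The second bound also holds if $L=T^{1/2}$ and $z$ lies in $C$.
\end{proposition}

\begin{proof}
Insert \eqref{eq_c1}, \eqref{eq_c2} and \eqref{eq_c3} into \eqref{eq_dyadic}. Up to $T^\epsilon$, we obtain respectively
\[
T^3L^5+T^2L^{25/3}+T^{3/2}L^{10},\qquad T^3L^3+T^2L^{19/3},\qquad T^3L^3+T^2L^5+T^{3/2}L^6.
\]
In each of the first two expressions, the terms are equal when $T=L^{10/3}$. In the third they are equal when $T=L^2$.
\end{proof}

\subsection{Proof of Theorem \ref{thA}}
Take $T\asymp\lambda^{1/2}$ and $L=T^{3/10}$. By \eqref{eq_lower} and Propositions \ref{prop_first}, \ref{prop_K11} and \ref{prop_Kmn},
\begin{equation}\label{eq_bulk}
|\Phi(z)|^2\ll\frac{T^{3+\epsilon}}L=T^{27/10+\epsilon}\qquad\text{whenever }H\le T^{3/10}.
\end{equation}
The height is bounded on $C$, so Theorem \ref{thA} follows.\qed

\subsection{Proof of Theorem \ref{thB}}
Put $P(x)=\sum_{\gamma\in\Gamma}k_0(z^{-1}\gamma x)$. Unfolding gives
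\[
\int_X\Phi(x)P(x)\,dx=\cH(k_0)(\Phi)\,\Phi(z),\qquad\int_X|P(x)|^2dx\le K_{1,1}(z).
\]
If $x$ is in the support of $P$, its lattice has a primitive vector of length $O(\ell_1)$. Hence $E(x,s)\gg_sH^s$ for $s>1$. Lemma \ref{lem_mass}, with $s=1+\epsilon$ and with $s=4/3$, gives
\[
\int_{\operatorname{supp}P}|\Phi(x)|^2dx\ll\frac{T^\epsilon}{L(1,\Phi,\Ad)}\min\Bigl(\frac1H,\frac T{H^{4/3}}\Bigr).
\]
By the Cauchy--Schwarz inequality and Proposition \ref{prop_K11}, for every $z$,
\[
|\Phi(z)|^2\ll\frac{T^\epsilon}{L(1,\Phi,\Ad)}\Bigl(\frac{T^3}H+T^{5/2}\Bigr).
\]
We use this when $H>T^{3/10}$, and \eqref{eq_bulk} together with \eqref{eq_Li} otherwise. This proves the first assertion. For self-dual $\Phi$, we have $L(1,\Phi,\Ad)\gg\lambda^{-\epsilon}$ by \cite[Corollary C]{RW}; see the remarks following \cite[Theorem 3]{BHM}.\qed

\subsection{Proof of Theorem \ref{thC}}
Take $L=T^{1/2}$. For every form with $\lambda\le T^2$, the first inequality of Proposition \ref{prop_first}, with Propositions \ref{prop_K11} and \ref{prop_Kmn}, gives
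\begin{equation}\label{eq_individual}
\|\Phi_{|C}\|_\infty\cdot\frac1L\sum_p|a_\Phi(p)|\ll T^{5/4+\epsilon}.
\end{equation}

To bound the sum from below for most forms, we use V.~Blomer's orthogonality relation \cite[Theorem 5]{Bl} for the Fourier coefficients $A_\Phi(p,p)=|a_\Phi(p)|^2-1$. We need only the following consequence of it. There are weights $h_T(\Phi)\ge0$ such that
\[
\mathcal W:=\sum_\Phi\frac{h_T(\Phi)}{L(1,\Phi,\Ad)}\ll T^{5+\epsilon}
\]
and, for primes $p,q\le2T^{1/2}$,
\[
\sum_\Phi\frac{h_T(\Phi)}{L(1,\Phi,\Ad)}A_\Phi(p,p)A_\Phi(q,q)=\mathbf 1_{p=q}\mathcal W+O(T^{4+\epsilon}).
\]
These weights are $\asymp1$ on the set $\mathcal S$ of forms with $\lambda\le T^2$ whose spectral parameter is at distance at least a certain absolute constant from the walls. By the Weyl law \cite{LM}, the set $\mathcal S$ omits only $o(T^5)$ of the forms with $\lambda\le T^2$.

Removing the weights by \eqref{eq_Li}, we obtain
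\[
\sum_{\Phi\in\mathcal S}\Bigl(\sum_pA_\Phi(p,p)\Bigr)^2+\sum_{\Phi\in\mathcal S}\sum_pA_\Phi(p,p)^2\ll LT^{5+\epsilon}.
\]
Fix a small $\kappa>0$. By Markov's inequality, applied to these sums and to $\mathcal W$, and by the Weyl law, all but $o(T^5)$ of the forms satisfy
\[
\sum_p|a_\Phi(p)|^2\gg\frac L{\log L},\quad\sum_p|a_\Phi(p)|^4\ll LT^\kappa,\quad L(1,\Phi,\Ad)\ge T^{-\kappa},\quad\lambda\ge T^{2-\kappa}.
\]
For such a form, H\"older's inequality gives
\[
\sum_p|a_\Phi(p)|\ge\Bigl(\sum_p|a_\Phi(p)|^2\Bigr)^{3/2}\Bigl(\sum_p|a_\Phi(p)|^4\Bigr)^{-1/2}\gg LT^{-\kappa}.
\]
Taking $\kappa$ small in terms of $\epsilon$, we deduce Theorem \ref{thC} from \eqref{eq_individual} and Theorem \ref{thB}.\qed

\end{document}
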